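\documentclass[11pt,twoside]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\def\K{\mathcal{K}}
\def\P{\mathcal{P}}
\def\St{\mathcal{S}}
\def\C{\mathcal{C}}
\def\RP{\mathbb{RP}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\noindent{\bf\LARGE Cup Products and Minimal Finite Models}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that the cup length of a topological space with $N$ points is $O(\log N\log\log N)$. It follows that the minimal finite models of the real projective space $\RP^n$ have $\exp(n^{1-o(1)})$ points, although $\RP^n$ can be triangulated with $\exp(O(\sqrt n))$ vertices. The same lower bound holds for complex projective spaces, symplectic manifolds and products of $n$ spheres of arbitrary dimensions. The proof is based on Morse theory for the mutual information of random points of a poset.
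\end{abstract}

\noindent{\small \it 2020 Mathematics Subject Classification. \rm 55P15, 55M30, 06A11, 57Q15, 94A17.}

\noindent{\small \it Key words and phrases. \rm Finite Spaces, Posets, Cup Length, Projective Spaces, Morse Theory.}

\section{Introduction}

A \textit{finite model} of a space $Y$ is a finite topological space weakly homotopy equivalent to $Y$. It is \textit{minimal} if no finite model of $Y$ has fewer points, and we write $N(Y)$ for this number of points. The purpose of this paper is to show that $N(Y)$ is large whenever the cohomology of $Y$ has a long nonzero product.

Barmak and Minian \cite{BM} found the minimal finite models of the spheres and of the finite graphs. In particular $N(S^n)=2n+2$. Cianci and Ottina \cite{CO} proved that $N(\RP^2)=13$ and $N(T^2)=16$, where $T^n$ denotes the $n$-dimensional torus. They also exhibited finite models of $\RP^n$ and $T^n$, with $(3^{n+1}-1)/2$ and $4^n$ points respectively, and asked whether these are minimal. It was not known whether these spaces, in contrast with the spheres, need anything close to exponentially many points.

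\medskip

The \textit{cup length} $\cl(Y)$ is the largest $n$ for which there are $n$ cohomology classes of $Y$ of positive degree with nonzero product. We allow classes of any degrees, with coefficients in any local systems. Our main result is the following.

\begin{theorem}\label{main}
There are absolute constants $C,c>0$ such that every finite space $X$ with $N\ge 3$ points satisfies
$$\cl(X)\le C\log N\,\log\log N .$$
Consequently, every finite model of a CW complex of cup length at least $n\ge 2$ has at least $\exp(cn/\log n)$ points.
\end{theorem}

The models of $T^n$ with $4^n$ points show that this is optimal up to the factor $\log\log N$. For projective spaces we obtain the order of $\log N(\RP^n)$ up to a logarithm.

\begin{theorem}\label{projective}
For every $n\ge 2$,
$$\exp(cn/\log n)\le N(\RP^n)\le \tfrac12(3^{n+1}-1).$$
The lower bound holds also for $\mathbb{CP}^n$, for $\mathbb{HP}^n$, for every closed symplectic manifold of dimension $2n$ and for every product of $n$ spheres of positive dimensions. It applies, in particular, to the number of cells of any regular CW structure on these spaces.
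\end{theorem}

The earlier lower bounds come from triangulations. By McCord's theorem \cite{Mcc}, a finite $T_0$-space with $N$ points is weakly equivalent to a simplicial complex with $N$ vertices. For a long time the best bounds for the number of vertices were quadratic in $n$ (cf.\ \cite{AM}). Recently Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{F} proved that a complex homotopy equivalent to $\RP^n$ has at least $\frac12\exp(\sqrt n/2)$ vertices. They obtained bounds of the form $\exp(\Omega(\sqrt n))$ for the other spaces above as well, with a bound on the dimensions of the factors in the case of products of spheres. They also triangulated $\RP^n$ with at most $\exp(10\sqrt n)$ vertices. Hence no argument which only counts vertices can give Theorem \ref{projective}. The transitivity of the order has to be used.

\medskip

We do not settle the question of Cianci and Ottina, and we do not know whether the factor $\log n$ can be removed. As we explain in section 5, a positive answer to their question for $\RP^n$ would imply Kalai's $3^d$ conjecture on centrally symmetric polytopes.

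\medskip

Theorem \ref{main} is deduced from a statement about the chain complex of a poset, which may be useful elsewhere. Let $\K(X)$ be the order complex of $X$ and let $\Delta(X)$ be the full simplex with vertex set $X$.

\begin{theorem}\label{selection}
Let $X$ be a finite $T_0$-space with $N\ge3$ points. There is an augmentation preserving chain map $C_*(\K(X))\to C_*(\Delta(X))$ which vanishes in degrees greater than $C\log N\log\log N$ and sends each simplex $x_0<\dots<x_j$ to a linear combination of simplices all of whose vertices are less than or equal to $x_j$.
\end{theorem}

The idea of the proof is as follows. A point of $|\K(X)|$ can be read as an increasing path in $X$, which we cut into consecutive pieces. We embed $|\K(X)|$ in an open set of sequences of probability measures, one for each piece. For each measure we consider the number of bits needed to name a lower bound of a random point. This number is $O(\log N)$ for the first piece. The open set is designed so that the number drops by a constant factor from each piece to the next, and each drop costs $O(\log N)$ in Morse index. After $O(\log\log N)$ pieces, a single point lies below most of the measure.

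The use of an entropy function on a simplex to bound Morse indices is taken from \cite{F}, and it follows the pattern of Andreotti and Frankel \cite{AF}. The function of \cite{F} makes the whole reduction at once, at a cost of $O(\log^2N)$. We add three ingredients. The first is a function which performs one drop at a cost of $O(\log N)$ (section 3). The second is a sphere of parameters, which allows each step to depend on the outcome of the previous one (section 4). The third is a way of recovering local information from the Morse theory, so that classes of all degrees can be treated (sections 2 and 4).

\section{Preliminaries and the problem of the cup product}

We identify finite $T_0$-spaces with finite posets. For a point $x$ of a poset we put $U_x=\{y \mid y\le x\}$ and $F_x=\{y\mid y\ge x\}$. For a nonempty subset $\sigma$ we denote by $F_\sigma=\bigcap_{x\in\sigma}F_x$ the set of its upper bounds. The simplices of $\K(X)$ are the nonempty chains of $X$, with their vertices written in increasing order. All logarithms are natural unless a base is shown.

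We recall two facts from \cite{Mcc} (see also \cite{Bar}). Every finite space is homotopy equivalent to a quotient of it which is $T_0$, and every finite $T_0$-space $X$ is weakly equivalent to $|\K(X)|$. Thus, if $X$ is a finite model of a CW complex $Y$, then $|\K(X)|\simeq Y$.

\begin{defi}
The \textit{cup length} $\cl(Y)$ of a nonempty CW complex $Y$ is the supremum of the integers $n\geq 0$ for which there are local systems of abelian groups $M_i$ and classes $\alpha_i\in H^{d_i}(Y;M_i)$, $d_i>0$, such that $\alpha_1\smile\dots\smile\alpha_n\ne0$ in $H^*(Y;M_1\otimes\dots\otimes M_n)$. For a finite $T_0$-space we put $\cl(X)=\cl(|\K(X)|)$, and for other finite spaces we use the $T_0$ quotient.
\end{defi}

This is at least the usual cup length over any commutative ring.

\medskip

Let $X$ be a finite $T_0$-space. The letters $\sigma,\tau$ will denote simplices of $\Delta(X)$, that is, nonempty subsets of $X$. We orient them arbitrarily, with the usual convention for vertices, and we write $[\tau:\sigma]$ for the coefficient of $\sigma$ in $\partial\tau$.

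\begin{defi}
Let $\C$ be a cochain complex with subcomplexes $\C_\sigma$ such that $\C_\tau\subseteq \C_\sigma$ whenever $\sigma\subseteq\tau$. A \textit{system of degree $d$} in $\C$ is a family of cochains $\omega^\sigma\in\C_\sigma^{\,d+\dim\sigma}$ such that
\begin{equation}\label{system}
\delta\omega^\sigma=\sum_\tau[\tau:\sigma]\,\omega^\tau\qquad\text{for every }\sigma .
\end{equation}
The cochain $\sum_{x\in X}\omega^{\{x\}}$ is then a cocycle, and its class in $H^d(\C)$ is the \textit{class} of the system. The system has \textit{length at most $t$} if $\omega^\sigma=0$ whenever $\dim\sigma>t$.
\end{defi}

If $\C$ is the integral dual of a chain complex $C_*$, then \eqref{system} says that $c\mapsto\sum_\sigma\omega^\sigma(c)\,\sigma$ is a chain map $C_{*+d}\to C_*(\Delta(X))$. The class of the system is represented by the composition of this map with the augmentation.

In a system of length at most $t$, the cochains $\omega^\sigma$ with $\dim\sigma=t$ are cocycles.

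\begin{lemma}\label{shorten}
Let $(\omega^\sigma)$ be a system of length at most $t$, where $t\geq0$. Suppose that $\omega^\sigma$ is a coboundary in $\C_\sigma$ for every $t$-simplex $\sigma$. Then there is a system of length at most $t-1$ with the same class. In particular, if $t=0$ the class is zero.
\end{lemma}

\begin{proof}
For $\dim\sigma=t$ choose $\beta^\sigma\in\C_\sigma$ with $\delta\beta^\sigma=\omega^\sigma$, and put $\beta^\sigma=0$ for the other simplices. The cochains
$$\omega^\sigma-\delta\beta^\sigma-\sum_\tau[\tau:\sigma]\,\beta^\tau$$
belong to $\C_\sigma$ and vanish for $\dim\sigma\ge t$. They satisfy \eqref{system} because $\partial\partial=0$ in $C_*(\Delta(X))$. Their sum over the vertices differs from the old one by $\delta\sum_x\beta^{\{x\}}$.
\end{proof}

By a \textit{system on $\K(X)$} we mean a system in the simplicial cochain complex of $\K(X)$, possibly with local coefficients, where $\C_\sigma$ consists of the cochains which vanish on $\K(X\smallsetminus F_\sigma)$. A chain lies in this subcomplex exactly when its maximum is not an upper bound of $\sigma$. Therefore Theorem \ref{selection} asserts that there is a short integral system on $\K(X)$ of degree $0$ and class $1$.

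\medskip

The next result is a variant of the classical Lusternik--Schnirelmann argument.

\begin{prop}\label{cup}
If there is an integral system on $\K(X)$ of degree $0$, class $1$ and length at most $m$, then $\cl(X)\le m$.
\end{prop}

\begin{proof}
Let $(\omega^\sigma)$ be a system on $\K(X)$ with class $\gamma$ and length at most $t\geq 0$, and let $\alpha$ be a cocycle of positive degree, both with arbitrary local coefficients. We claim that $\gamma\smile[\alpha]$ is the class of a system of length at most $t-1$. The proposition follows by applying the claim $m+1$ times.

We use the Alexander--Whitney formula for the product. If $\omega^\sigma\smile\alpha$ is nonzero on a chain, then the last vertex of the front face lies in $F_\sigma$, and hence so does the whole back face. Thus $\omega^\sigma\smile\alpha\in\C_\sigma$, and it depends only on the restriction of $\alpha$ to $\K(F_\sigma)$. Since $\alpha$ is a cocycle, $(\omega^\sigma\smile\alpha)$ is a system, with class $\gamma\smile[\alpha]$ and length at most $t$.

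Let $\dim\sigma=t$ and $x\in\sigma$. The complex $\K(F_\sigma)$ is contained in the cone $\K(F_x)$, so there is a cochain $\beta$ on $\K(X)$ with $\alpha=\delta\beta$ on $\K(F_\sigma)$. As $\omega^\sigma$ is a cocycle,
$$\omega^\sigma\smile\alpha=\omega^\sigma\smile\delta\beta=\pm\,\delta(\omega^\sigma\smile\beta),$$
and $\omega^\sigma\smile\beta\in\C_\sigma$. The claim now follows from Lemma \ref{shorten}.
\end{proof}

\begin{example}
The inclusion $\K(X)\subseteq\Delta(X)$ gives a system of length $\dim\K(X)$. For this system the proposition is the obvious bound of the cup length by the dimension.
\end{example}

\section{Random pairs of points and mutual information}

In this section $Q$ is a finite poset with $M\geq 2$ points and $a$ is a real number with $e^a\ge\max\{M,8\}$. We put $k=\lceil 256a\rceil$.

For a finite set $Z$, let $\P(Z)$ be the simplex of probability measures on $Z$ and $\P^\circ(Z)$ its interior. The uniform measure on $Q$ is denoted by $u$. The entropy and the relative entropy are
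$$H(\mu)=-\sum_w\mu(w)\log\mu(w),\qquad \KL(\nu|q)=\sum_z\nu(z)\log\frac{\nu(z)}{q(z)}.$$
Recall that $\KL(\nu|q)$ is nonnegative and convex in $\nu$, and that $0\le H(\mu)\le a$ for $\mu\in\P(Q)$.

Given $\pi\in\P(Q\times Q)$, we always denote by $\nu$ its first marginal and by $\mu$ its second marginal. The \textit{mutual information} of $\pi$ is $I(\pi)=H(\nu)+H(\mu)-H(\pi)$. It is nonnegative and it vanishes on product measures. We define
$$\Lambda(\pi)=I(\pi)+a\cdot\pi\{(z,w)\mid z\not\le w\}.$$
The next lemma says that $\Lambda(\pi)$ bounds the cost of finding a lower bound of a $\mu$-random point by sampling from $\nu$.

\begin{lemma}\label{cover}
For every $\pi\in\P^\circ(Q\times Q)$,
$$-\sum_w\mu(w)\log\big(\nu(U_w)+e^{-a}\big)\le\Lambda(\pi).$$
\end{lemma}

\begin{proof}
Let $K(z,w)$ be $1$ if $z\le w$ and $e^{-a}$ otherwise. Put $Z_w=\sum_z\nu(z)K(z,w)$, so that $Z_w\le\nu(U_w)+e^{-a}$. Then $\pi'(z,w)=\nu(z)\mu(w)K(z,w)/Z_w$ is a probability measure, and
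$$0\le\KL(\pi|\pi')=\Lambda(\pi)+\sum_w\mu(w)\log Z_w.\qedhere$$
\end{proof}

From now on $\pi\in\P^\circ(Q\times Q)$, and we regard it as a square matrix. Let
$$B=\pi-\nu\mu^T,\qquad T=\diag(\nu)^{-1/2}\,B\,\diag(\mu)^{-1/2}.$$
The operator norm $\rho(\pi)$ of $T$ is the \textit{maximal correlation} of $\pi$.

A tangent vector to $\P^\circ(Q\times Q)$ is a matrix $\dot\pi$ whose entries add up to zero. We denote its marginals by $\dot\nu,\dot\mu$ and we put
$$\xi=\diag(\nu)^{-1/2}\dot\nu,\qquad \zeta=\diag(\mu)^{-1/2}\dot\mu .$$
Primes will denote derivatives at $h=0$ along the line $\pi+h\dot\pi$. For example, $\KL(\nu|q)''=|\xi|^2$ and $H(\mu)''=-|\zeta|^2$.

The relation between mutual information and maximal correlation is classical (cf.\ \cite{AG}). We need it in the following form.

\begin{lemma}\label{hessI}
For every tangent vector, $\Lambda''=I''\ge-2\rho(\pi)\,|\xi|\,|\zeta|$.
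\end{lemma}

\begin{proof}
The difference $\Lambda-I$ is linear, and $I''=\sum\dot\pi^2/\pi-|\xi|^2-|\zeta|^2$. Put $f(z,w)=\dot\nu(z)/\nu(z)+\dot\mu(w)/\mu(w)$. Since the entries of $\dot\nu$ add up to zero,
$$\sum\dot\pi f=|\xi|^2+|\zeta|^2,\qquad \sum\pi f^2=|\xi|^2+|\zeta|^2+2\xi^TT\zeta .$$
Adding the inequalities $\dot\pi^2/\pi\ge2\dot\pi f-\pi f^2$ over all the entries we obtain $I''\ge-2\xi^TT\zeta$.
\end{proof}

Thus $I$ is almost convex where $\rho$ is small. We will keep $\rho$ small by means of a penalty. Since $\rho$ is not smooth, we replace it with a function defined by the logarithmic barrier of semidefinite programming. For $t>0$ let
$$G(t,\pi)=\begin{pmatrix}t\diag(\nu)&B\\ B^T&t\diag(\mu)\end{pmatrix}.$$
This matrix is positive definite if and only if $t>\rho(\pi)$. If $s_1,\dots,s_M$ are the singular values of $T$, then
\begin{equation}\label{det}
\det G(t,\pi)=\prod_z\nu(z)\prod_w\mu(w)\prod_{i=1}^M(t^2-s_i^2).
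\end{equation}

\begin{defi}
For $0<\eta\le1/(4M)$ we define
$$r_\eta(\pi)=\min_{t>\rho(\pi)}\big(t-\eta\log\det G(t,\pi)\big).$$
\end{defi}

The function being minimized has positive second derivative in $t$, and it tends to $+\infty$ at both ends of the interval. Hence the minimum is attained at a unique point $t(\pi)$. By the implicit function theorem, $t(\pi)$ and $r_\eta(\pi)$ are smooth functions of $\pi$.

\begin{lemma}\label{barrier}
The function $r_\eta$ has the following properties.
\begin{enumerate}
\item[(a)] $\rho(\pi)<2r_\eta(\pi)$ for every $\pi$.
\item[(b)] For each $\varepsilon>0$, $r_\eta$ tends to $0$ as $\eta\to0$, uniformly on the product measures whose marginals have all their entries at least $\varepsilon$.
\item[(c)] At every $\pi$ there is a subspace of tangent vectors, of codimension at most $k+1$, on which $r_\eta''\ge-\frac2k|\xi|\,|\zeta|$.
\end{enumerate}
\end{lemma}

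\begin{proof}
By \eqref{det}, $\det G\le t^{2M}$. Therefore $t-\eta\log\det G\ge t-2M\eta\log t\ge t/2$, which proves (a).

For a product measure we have $T=0$. Taking $t=\eta$ gives $0<r_\eta(\pi)\le\eta-2M\eta\log(\eta\varepsilon)$, which proves (b).

To prove (c), let $G=G(t(\pi),\pi)$, let $D$ be the diagonal matrix with blocks $\diag(\nu)$ and $\diag(\mu)$, and put $P=\eta D^{1/2}G^{-1}D^{1/2}$. This matrix is positive definite. The derivative with respect to $t$ vanishes at $t(\pi)$, and this says that $\tr P=1$. Write $P$ as a convex combination of matrices $vv^T$ with $v=(v_1,v_2)$ a unit vector. Since $|v_1||v_2|\le\frac12$, the singular values of the upper right block $P_{12}$ add up to at most $\frac12$. Hence at most $k$ of them exceed $\frac1{2k}$.

Consider the tangent vectors for which $t(\pi)'=0$ and $\xi$ is orthogonal to the left singular vectors of $P_{12}$ with singular value greater than $\frac1{2k}$. These are at most $k+1$ linear conditions. By the first one, $r_\eta''$ can be computed with $t$ fixed. The diagonal blocks of $G$ are then linear in $\pi$, and $B''=-2\dot\nu\dot\mu^T$. Therefore
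$$r_\eta''=\eta\tr(G^{-1}G'G^{-1}G')-\eta\tr(G^{-1}G'')\ \ge\ -\eta\tr(G^{-1}G'')=4\,\xi^TP_{12}\,\zeta .$$
By the remaining conditions, the last expression is at least $-\frac2k|\xi||\zeta|$.
\end{proof}

We can now define the function which performs one step of the reduction. For $q\in\P^\circ(Q)$ and a real number $g\ge1$, let
\begin{equation}\label{Phi}
\Phi(\pi;q,g)=\frac1{16}\Big(g-\KL(\nu|q)+\frac ga\,H(\mu)\Big)-\Lambda(\pi)-8\sqrt{ag}\;r_\eta(\pi).
\end{equation}
It is a smooth function of $(\pi,q,g)$, and $\Phi\le g/8$.

\begin{prop}\label{step}
Suppose that $\Phi(\pi;q,g)>0$. Then $\Lambda(\pi)<g/8$, and there is a subspace of tangent vectors at $\pi$, of codimension at most $k+1$, on which $\Phi''\le0$. Here $q$ and $g$ are kept fixed.
\end{prop}

\begin{proof}
The first term of \eqref{Phi} is at most $g/8$, and $\Lambda$ and $r_\eta$ are nonnegative. Hence $\Lambda(\pi)<g/8$ and $r_\eta(\pi)<\frac1{64}\sqrt{g/a}$. By Lemma \ref{barrier}(a), $\rho(\pi)<\frac1{32}\sqrt{g/a}$.

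On the subspace given by Lemma \ref{barrier}(c) we have, by Lemma \ref{hessI},
\begin{align*}
\Phi''&\le-\frac1{16}\Big(|\xi|^2+\frac ga|\zeta|^2\Big)+2\rho(\pi)|\xi||\zeta|+\frac{16\sqrt{ag}}{k}|\xi||\zeta|\\
&\le\Big(-\frac18+\frac1{16}+\frac1{16}\Big)\sqrt{\frac ga}\;|\xi||\zeta|=0 .\qedhere
\end{align*}
\end{proof}

\begin{remark}
The codimension does not depend on $g$. This is what allows us to repeat the step while $g$ goes down from $a+1$ to a constant.
\end{remark}

\section{Short systems on the order complex}

Throughout this section $X$ is a finite $T_0$-space with $N\ge2$ points. We put
$$a=3\log N,\qquad k=\lceil256a\rceil,\qquad J=\lceil\log_8(14a)\rceil,\qquad b=J(k+2).$$
Note that $J\ge2$. Our aim is to construct an integral system on $\K(X)$ of degree $0$, class $1$ and length at most $b+1$.

We will apply section 3 to the auxiliary poset
$$Q=\{(w_1,w_2,w_3)\in X^3\mid w_1\le w_2\le w_3\},$$
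in which $z\le w$ means that $z_1\le w_1$, $z_2\ge w_2$ and $z_3\le w_3$. The order is reversed in the second coordinate. The number $M$ of points of $Q$ satisfies $2\le M\le N^3=e^a$, and $e^a\ge 8$. For a simplex $\sigma$ of $\Delta(X)$, let
$$Q_\sigma=\{w\in Q\mid w_3\in F_\sigma\}.$$
We say that $z\in Q$ is \textit{popular} for $\mu\in\P(Q)$ if $\mu(F_z)>\frac12$. The reason for introducing $Q$ is the next lemma.

\begin{lemma}\label{popular}
If every element of $\sigma$ is the first coordinate of a popular point for $\mu$, then $\mu(Q_\sigma)>\frac12$.
\end{lemma}

\begin{proof}
Fix a popular point $z$. If $z'$ is any popular point, there exists $v\in F_z\cap F_{z'}$, and then $z'_1\le v_1\le v_2\le z_2\le z_3$. Thus $z_3\in F_\sigma$, and so $F_z\subseteq Q_\sigma$.
\end{proof}

We now cut the points of $|\K(X)|$ into pieces, as in the edgewise subdivision of a simplex \cite{EG}.

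\begin{lemma}\label{pieces}
There are continuous maps $m_0,\dots,m_J:|\K(X)|\to\P(Q)$ with the following properties.
\begin{enumerate}
\item[(a)] For $1\le j\le J$, every point of the support of $m_{j-1}(p)$ is less than or equal to every point of the support of $m_j(p)$.
\item[(b)] If $p\in|\K(X\smallsetminus F_\sigma)|$, then $m_J(p)(Q_\sigma)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=\sum t_ix_i$ with $x_0<\dots<x_n$. Divide the interval $[0,3J+3]$ into consecutive intervals $L_0,\dots,L_n$, where $L_i$ has length $(3J+3)t_i$. For $1\le l\le3J+3$, let $p_l\in\P(X)$ be the measure which gives to $x_i$ the length of $L_i\cap[l-1,l]$. It is well defined and continuous in $p$, and it is supported on the vertices $x_i$ with $t_i>0$. If $l<l'$, every point of the support of $p_l$ is less than or equal to every point of the support of $p_{l'}$. Therefore
$$m_j(p)=p_{j+1}\otimes p_{2J+2-j}\otimes p_{2J+3+j}$$
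is a measure on $Q$, and (a) and (b) hold.
\end{proof}

Let $\St=\P^\circ(Q\times Q)^J$. A point of $\St$ will be written $s=(\pi_1,\dots,\pi_J)$, and the marginals of $\pi_j$ are $\nu_j$ and $\mu_j$. Given a parameter $q=(q_2,\dots,q_J)\in\P^\circ(Q)^{J-1}$, we put $q_1=u$ and
$$g_1=a+1,\qquad g_j=1-\sum_w\mu_{j-1}(w)\log q_j(U_w)\quad(2\le j\le J).$$
For fixed $q$, each $g_j$ is an affine function of $s$, and $g_j\ge1$. We define
$$\Phi_j(q,s)=\Phi(\pi_j;q_j,g_j)\qquad(1\le j\le J).$$
The number $\eta$ which enters in $\Phi$ will be fixed in Lemma \ref{embed}. The two lemmas before it hold for every $0<\eta\le 1/(4M)$.

The steps fit together when the parameter of each one is given by the outcome of the previous one. Let $\kappa:\St\to\P^\circ(Q)^{J-1}$ be the map
$$\kappa(s)=\Big(\frac{\nu_1+u}2,\dots,\frac{\nu_{J-1}+u}2\Big).$$

\begin{lemma}\label{fixed}
If $\Phi_j(\kappa(s),s)>0$ for every $j$, then $\mu_J$ has a popular point.
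\end{lemma}

\begin{proof}
Write $\Lambda_j=\Lambda(\pi_j)$. By Proposition \ref{step}, $\Lambda_j<g_j/8$. Since $w\in U_w$, for $q=\kappa(s)$ and $j<J$ we have $q_{j+1}(U_w)\ge\frac12(\nu_j(U_w)+e^{-a})$. Lemma \ref{cover} then gives
$$g_{j+1}\le1+\log2+\Lambda_j<2+\Lambda_j.$$
By induction, $\Lambda_j<\frac27+a\,8^{-j}$. Hence $\Lambda_J<\frac5{14}$. By Lemma \ref{cover} and Jensen's inequality,
$$\sum_z\nu_J(z)\mu_J(F_z)=\sum_w\mu_J(w)\nu_J(U_w)\ge e^{-\Lambda_J}-e^{-a}>\frac9{14}-\frac18>\frac12 .$$
Thus $\mu_J(F_z)>\frac12$ for some $z$.
\end{proof}

We cannot substitute $q=\kappa(s)$ in the functions $\Phi_j$, because the bound on their second derivatives would be lost. Instead, we let $q$ vary over a sphere. The dimension of this sphere will be added to the Morse indices, and it will be subtracted again by an intersection argument.

Let $d=(J-1)(M-1)\ge1$. The set $\kappa(\St)$ has compact closure in $\P^\circ(Q)^{J-1}$. Choose a diffeomorphism between $\P^\circ(Q)^{J-1}$ and $\mathbb R^d$ which takes $\kappa(\St)$ into the open unit ball. The projection $\mathbb R^{d+1}\to\mathbb R^d$ then defines a smooth map $\theta\mapsto q(\theta)$ from the unit sphere $S^d$ to $\P^\circ(Q)^{J-1}$. There is a continuous map $\widetilde\kappa$ from $\St$ to the open upper hemisphere such that $q(\widetilde\kappa(s))=\kappa(s)$.

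\begin{defi}
We define the following open subsets of $S^d\times\St$:
\begin{align*}
E&=\{(\theta,s)\mid\Phi_j(q(\theta),s)>0\text{ for every }j\},\\
A_\sigma&=\{(\theta,s)\in E\mid\mu_J(Q_\sigma)<\tfrac12\}.
\end{align*}
\end{defi}

If $\sigma\subseteq\tau$, then $A_\sigma\subseteq A_\tau$. By a \textit{system on $E$} we mean a system in the integral singular cochain complex of $E$, with $\C_\sigma=C^*(E,A_\sigma)$.

\begin{lemma}\label{morse}
The spaces $E$ and $A_\sigma$ have the homotopy type of CW complexes of dimension at most $d+b$. Hence $H^i(E,A_\sigma)=0$ for $i>d+b+1$.
\end{lemma}

\begin{proof}
On $E$ consider the smooth function
$$\Psi=-\sum_j\log\Phi_j-\sum_j\sum_{z,w}\log\pi_j(z,w).$$
On $A_\sigma$ add to it the term $-\log(\frac12-\mu_J(Q_\sigma))$. The functions $\Phi_j\le g_j/8$ are bounded above, because $q(S^d)$ is compact. Hence each summand of $\Psi$ is bounded below. On a sublevel set of $\Psi$, the arguments of all the logarithms are therefore bounded away from $0$. It follows that the sublevel sets are compact.

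Fix a point $(\theta,s)$ of the domain and consider tangent vectors $(\dot\pi_1,\dots,\dot\pi_J)$ to $\St$, with $\theta$ fixed. Require, for each $j$, that $g_j'=0$ and that $\dot\pi_j$ lies in the subspace given by Proposition \ref{step}. These are at most $J(k+2)=b$ linear conditions. Since $g_j$ is affine, it is constant along the lines with these directions, and so $\Phi_j''\le0$ and $(-\log\Phi_j)''\ge0$. The double sum in $\Psi$ has positive definite Hessian, and the extra term for $A_\sigma$ is convex. Thus $\Psi''$ is positive definite on a subspace of codimension at most $d+b$ in the tangent space of $S^d\times\St$.

The manifold $S^d\times\St$ is a bounded subset of a Euclidean space. Adding to $\Psi$ a generic linear function we obtain a Morse function \cite[Chapter 1, \S7]{GP}. Its sublevel sets are still compact, and its second derivatives along lines in $\St$ are those of $\Psi$. So all its critical points have index at most $d+b$. By \cite[Theorem 3.5]{Mil}, a manifold with a Morse function whose sublevel sets are compact has the homotopy type of a CW complex with one $i$-cell for each critical point of index $i$. This proves the first statement. The second follows from the exact sequence of the pair.
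\end{proof}

Next we show that the order complex fits inside $E$ for all the values of the parameter at once. This is where transitivity is used.

\begin{lemma}\label{embed}
If $\eta$ is small enough, there is a continuous map $\iota:|\K(X)|\times S^d\to E$ of the form $\iota(p,\theta)=(\theta,s(p,\theta))$ which sends $|\K(X\smallsetminus F_\sigma)|\times S^d$ into $A_\sigma$, for every $\sigma$.
\end{lemma}

\begin{proof}
Given $(p,\theta)$, write $m_j=m_j(p)$ and $q=q(\theta)$. Define $n_1=m_0$ and
$$n_j=\sum_{v\in Q}m_{j-1}(v)\;q_j(\,\cdot\mid U_v)\qquad(2\le j\le J),$$
where $q_j(\,\cdot\mid U_v)$ is the measure $q_j$ conditioned on $U_v$. For $0\le\varepsilon<\frac12$ put
$$\pi_j=\big((1-\varepsilon)n_j+\varepsilon u\big)\otimes\big((1-\varepsilon)m_j+\varepsilon u\big).$$
The sum of the first two terms of \eqref{Phi} is
$$\Phi_j^0=\frac1{16}\Big(g_j-\KL(\nu_j|q_j)+\frac{g_j}aH(\mu_j)\Big)-\Lambda(\pi_j).$$
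It makes sense also for $\varepsilon=0$, and it is a continuous function of $(p,\theta,\varepsilon)$.

Suppose $\varepsilon=0$. If $z$ is in the support of $n_j$ and $w$ is in the support of $m_j$, then $z\le v\le w$ for some $v$ in the support of $m_{j-1}$, by Lemma \ref{pieces}(a). Since $\pi_j$ is a product measure, it follows that $\Lambda(\pi_j)=0$. Moreover $\KL(n_1|u)\le a=g_1-1$, and for $j\ge2$ convexity gives
$$\KL(n_j|q_j)\le-\sum_vm_{j-1}(v)\log q_j(U_v)=g_j-1.$$
Therefore $\Phi_j^0\ge\frac1{16}$.

By compactness we can fix $\varepsilon>0$ such that $\Phi^0_j\ge\frac1{32}$ for all $p$, $\theta$ and $j$. The marginals of the $\pi_j$ now have entries at least $\varepsilon/M$, and the $g_j$ are bounded. By Lemma \ref{barrier}(b), for $\eta$ small enough we have $\Phi_j>0$ for all $p$, $\theta$ and $j$. We put $s(p,\theta)=(\pi_1,\dots,\pi_J)$.

If $p\in|\K(X\smallsetminus F_\sigma)|$, then $\mu_J(Q_\sigma)\le\varepsilon<\frac12$ by Lemma \ref{pieces}(b).
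\end{proof}

We fix such an $\eta$, and we fix a singular cycle $[S^d]$ which represents the fundamental class of the sphere.

\begin{lemma}\label{thom}
There is a system on $E$ of degree $d$ whose class takes the value $1$ on the cycle $\iota_*(\{p\}\times[S^d])$, for every $p\in|\K(X)|$.
\end{lemma}

\begin{proof}
Let $\Gamma=\{(\theta,s)\in E\mid\theta=\widetilde\kappa(s)\}$, which is closed in $E$. It is the preimage of the diagonal under the map
$$E\to S^d\times S^d,\qquad(\theta,s)\mapsto(\theta,\widetilde\kappa(s)).$$
Pulling back the Thom class of the diagonal, we obtain a $d$-cocycle $\vartheta$ on $E$ which vanishes on the singular simplices contained in $E\smallsetminus\Gamma$. Since $\widetilde\kappa$ takes values in a hemisphere, the map $\theta\mapsto(\theta,\widetilde\kappa(s(p,\theta)))$ is homotopic to the inclusion of $S^d\times\{\text{north pole}\}$. This sphere meets the diagonal transversally in one point. Choosing the sign of $\vartheta$ suitably, we get that $\vartheta$ takes the value $1$ on all the cycles in the statement. It remains to find a system whose class is $[\vartheta]$.

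For $x\in X$, let $V_x$ be the open set of the points of $E$ at which $\mu_J$ has a popular point with first coordinate $x$. By Lemma \ref{fixed} the sets $V_x$ cover $\Gamma$, and by Lemma \ref{popular}
\begin{equation}\label{disjoint}
A_\sigma\cap\bigcap_{x\in\sigma}V_x=\emptyset .
\end{equation}
Let $C'_*$ be the complex generated by the singular simplices of $E$ which lie in some $V_x$ or in $E\smallsetminus\Gamma$. Let $C''_*$ be generated by those which lie in some $V_x$. We will compose three chain maps
$$C_{*+d}(E)\longrightarrow C'_{*+d}\longrightarrow C''_*\longrightarrow C_*(\Delta(X)).$$

The first one is given by iterated barycentric subdivision \cite[Proposition 2.21]{Hat}. Followed by the inclusion, it is chain homotopic to the identity. It sends the chains of any subspace of $E$ to chains of that subspace.

The second one is the cap product with $\vartheta$. It sends a singular simplex $c$ of dimension $j+d$ to $\vartheta(c|_{[j,\dots,j+d]})\;c|_{[0,\dots,j]}$. It is a chain map because $\vartheta$ is a cocycle. Its values lie in $C''_*$ because it vanishes on the simplices of $E\smallsetminus\Gamma$. It also preserves subspaces.

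To define the third one, $\chi$, choose for each generator $c$ of $C''_*$ a point $x(c)$ such that $c$ lies in $V_{x(c)}$. Put $\chi(c)=x(c)$ if $\dim c=0$. Otherwise let $\chi(c)$ be the cone over $\chi(\partial c)$ with apex $x(c)$. This is an augmentation preserving chain map. By induction on $\dim c$, if $\sigma$ occurs in $\chi(c)$ then some vertex of $c$ lies in $\bigcap_{x\in\sigma}V_x$. By \eqref{disjoint}, $\sigma$ does not occur in $\chi(c)$ when $c$ lies in $A_\sigma$.

Thus the coefficient of $\sigma$ in the composition is a cochain of the pair $(E,A_\sigma)$. These coefficients form a system of degree $d$. Its class is represented by $\vartheta$ composed with the first map, so it is $[\vartheta]$.
\end{proof}

We are ready to prove the main result of this section.

\begin{theorem}\label{short}
There is an integral system on $\K(X)$ of degree $0$, class $1$ and length at most $b+1$. In particular
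$$\cl(X)\le\big(\lceil768\log N\rceil+2\big)\,\big\lceil\log_8(42\log N)\big\rceil+1 .$$
\end{theorem}

\begin{proof}
Take the system of Lemma \ref{thom}. Its length is at most $\dim\Delta(X)=N-1$. By Lemma \ref{morse}, $H^{d+t}(E,A_\sigma)=0$ for every $\sigma$ and every $t>b+1$. Applying Lemma \ref{shorten} repeatedly, we obtain a system $(\omega^\sigma)$ on $E$ with the same class and length at most $b+1$.

Regard each simplex $c$ of $\K(X)$ as a singular simplex, using the order of its vertices, and define
$$\omega_X^\sigma(c)=\omega^\sigma\big(\iota_*(c\times[S^d])\big),$$
where $\times$ is the cross product of singular chains. Since $\partial(c\times[S^d])=\partial c\times[S^d]$, these cochains satisfy \eqref{system}. By Lemma \ref{embed}, $\omega_X^\sigma$ vanishes on $\K(X\smallsetminus F_\sigma)$. By Lemma \ref{thom}, $\sum_x\omega_X^{\{x\}}$ takes the value $1$ on every vertex. This is the required system. The bound on $\cl(X)$ follows from Proposition \ref{cup}.
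\end{proof}

For $N\ge3$ we have $b+1\le C\log N\log\log N$ with an absolute constant $C$. This proves Theorem \ref{selection}. We have made no attempt to optimize the constants.

\section{Minimal finite models of projective spaces}

\begin{proof}[Proof of Theorem \ref{main}]
Passing to the $T_0$ quotient does not increase the number of points, and the bound of Theorem \ref{short} is monotone in $N$. This gives the first statement.

Suppose that $X$ has $N$ points and $\cl(X)\ge n\ge2$. Then $N\ge3$, since a space with at most two points has no cohomology in positive degrees. Either $\log N\ge n$, or else $n\le C\log N\log n$. In both cases $\log N\ge cn/\log n$, with $c=\min\{1/C,\log2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{projective}]
All the spaces in the statement have cup length at least $n$. For the projective spaces take the $n$-th power of the generator of the cohomology with coefficients in $\mathbb Z_2$. For a symplectic manifold take the $n$-th power of the class of the symplectic form. For a product of spheres take the product of the classes of the factors. The lower bound follows from Theorem \ref{main}. The face poset of a finite regular CW complex is a finite model of it \cite{Bar}, which gives the assertion about cells.

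The upper bound is the model of \cite{CO}. The boundary of the $(n+1)$-dimensional cube has $3^{n+1}-1$ faces, and its quotient by the antipodal map is a regular CW structure on $\RP^n$.
\end{proof}

In the same way, $\exp(cn/\log n)\le N(T^n)\le4^n$. Local coefficients give further examples.

\begin{coro}
Let $Y$ be a connected finite CW complex with fundamental group $G$, and let $n\ge2$. Suppose that the map $H^n(G;L)\to H^n(Y;L)$ is nonzero for some $G$-module $L$. Then $N(Y)\ge\exp(cn/\log n)$. This applies to the $n$-dimensional lens spaces with nontrivial fundamental group and to the $n$-dimensional closed aspherical smooth manifolds.
\end{coro}

\begin{proof}
Let $\mathfrak I$ be the augmentation ideal of $\mathbb ZG$ and let $\mathfrak b\in H^1(G;\mathfrak I)$ be the Berstein class. By \cite{DR}, every element of $H^n(G;L)$ is the image of $\mathfrak b^n$ under a homomorphism of coefficients $\mathfrak I^{\otimes n}\to L$. Hence $\mathfrak b^n$ is nonzero in $Y$, and $\cl(Y)\ge n$.
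\end{proof}

\begin{example}
The Grassmannian of $m$-planes in $\mathbb C^{2m}$ is a symplectic manifold of dimension $2m^2$. Its Schubert decomposition has fewer than $4^m$ cells. However, for $m\ge2$ every regular CW structure on it has at least $\exp(cm^2/(2\log m))$ cells.
\end{example}

\begin{remark}
The minimal finite model of $S^n$ has about twice as many points as its minimal triangulation has vertices. For $\RP^n$ there is no polynomial relation between the two numbers. If $v$ is the least number of vertices of a triangulation of $\RP^n$, then $\log v$ has order $\sqrt n$ by \cite{F}. Theorem \ref{projective} then gives
$$N(\RP^n)\ge v^{\,c'\log v/\log\log v}$$
for an absolute constant $c'>0$.
\end{remark}

\begin{remark}
Let $\Pi$ be a centrally symmetric polytope of dimension $n+1$ with $f$ nonempty faces, including $\Pi$ itself. No proper face meets its opposite, so $\partial\Pi/\!\pm$ is a regular CW structure on $\RP^n$ with $(f-1)/2$ cells. Therefore the equality $N(\RP^n)=(3^{n+1}-1)/2$ would imply $f\ge3^{n+1}$, which is Kalai's conjecture \cite{Kal}.

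A more accessible problem is whether $\cl(X)=O(\log\#X)$ for all finite spaces $X$. In our proof the extra factor $\log\log N$ is the number $J$ of steps.
\end{remark}

\end{document}
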